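\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{challenge}[theorem]{Challenge}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\pos}{pos}
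\newcommand{\result}[1]{\begin{itemize}\item[$\blacktriangleright$]\emph{#1}\end{itemize}}

\begin{document}
\title{Large subsets of $\ell_\infty$-grids:\\ a dichotomy for the nonlinear Dvoretzky theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Every $n$-point metric space has a subset of size $n^{1-O(1/D)}$ which embeds into an ultrametric space with distortion $D$. The loss $1/D$ in the exponent is shown to be optimal, up to a power of $\log D$, for every class of target spaces which does not contain all finite metric spaces almost isometrically. For CAT(0) targets it is optimal up to a constant factor.
\end{abstract}

\section*{Introduction and Overview of the Results}

\noindent{\bf I.}
Let $\HH$ be a class of metric spaces, called the \emph{host}. Denote by $R_\HH(n,D)$ the largest number $r$ such that every $n$-point metric space has an $r$-point subset of distortion at most $D$ in $\HH$. We study the \emph{Ramsey defect}
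\[
\Delta_\HH(D)=1-\limsup_{n\to\infty}\frac{\log R_\HH(n,D)}{\log n}.
\]
The nonlinear Dvoretzky theorem \cite{BLMN,MN07,NT} gives $\Delta_\HH(D)\le 2e/D$ already for the class of ultrametric spaces. Passing to Hilbert space gains at most a constant factor \cite{BLMN}.

Can a richer host do substantially better? One has to exclude the \emph{universal} hosts, which contain every finite metric space almost isometrically. Non-universality is the metric counterpart of finite cotype, and Mendel and Naor \cite{MN08} proposed to investigate how metric cotype is related to the nonlinear Dvoretzky theorem. The question is already of interest for Alexandrov spaces. To our knowledge, the best lower bounds so far were of order $D^{-2}$ for nonnegative curvature \cite{BLMN,Oh} and $D^{-4}$ for nonpositive curvature \cite{KK}.

\medskip\noindent{\bf II.}
Our main result (Theorem \ref{main}) says that no non-universal host improves the power of $D$.
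\result{Either $\HH$ is universal, or there are $c,A>0$, depending on $\HH$, with
\[\Delta_\HH(D)\ge\frac{c}{D(\log D)^A}\qquad\text{for all }D\ge2.\]}
No convexity, linear structure or closure property of $\HH$ is assumed. In particular,
\result{$\Delta_\HH(D)=D^{-1+o(1)}$ as $D\to\infty$ for the class of nonnegatively curved Alexandrov spaces, and for every infinite dimensional Banach space of finite cotype.}

\medskip\noindent{\bf III.}
For hosts in which $\ell_\infty$-grids have the largest possible distortion, the logarithm disappears (Corollary \ref{sharp}). This determines the order of the defect in nonpositive curvature:
\result{for the class of all CAT(0) spaces and all $D\ge1$,
\[\frac1{2400\,D}\le\Delta_{\mathrm{CAT}(0)}(D)\le\frac{2e}{D}.\]}

\medskip\noindent{\bf IV.}
In all cases the test spaces are the grids $\{0,\dots,M-1\}^k$ with the sup-distance, where $M$ depends on $D$ and $k\to\infty$. Behind {\bf III} is a density theorem (Theorem \ref{density}):
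\result{for suitable $M=M(m)$ and all large $k$, each subset of size $M^{(1-\frac1{108m})k}$ contains a copy of $\{0,\dots,m\}^N$ with distortion at most $2$. Here $N$ may be prescribed arbitrarily.}

\medskip\noindent{\bf V.}
A non-universal host can contain high powers of a space $P$ only if $P$ behaves like a snowflake (Section \ref{s:powers}). So we have to find high powers of a space with small gaps inside a given large set $S$. This set may be an error correcting code, in which no coordinate can be changed on its own. We first couple the uniform distribution on $S$ to a nearby law of small variation (Section \ref{s:smooth}). We then show that a bounded number of random coordinates can be moved independently of each other, provided all remaining coordinates may move by one unit (Section \ref{s:product}). One application of this principle yields {\bf III} and {\bf IV}. Iterating it over many scales yields {\bf II}.

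\section{Hosts and Their Ramsey Defect}

The distortion of an injective map $f$ between metric spaces is $\mathrm{Lip}(f)\cdot\mathrm{Lip}(f^{-1})$. For a finite metric space $X$, let $c_\HH(X)$ be the infimum of the distortions of maps from $X$ into members of $\HH$.

\begin{definition}
The host $\HH$ is \emph{universal} if $c_\HH(X)=1$ for every finite metric space $X$. For $D\ge1$ put
\[
R_\HH(n,D)=\min_{|X|=n}\ \max\{|S|:\ S\subset X,\ c_\HH(S)\le D\}.
\]
\end{definition}

Without restriction, $\HH$ is closed under rescaling of metrics. Throughout, $\|\cdot\|$ is the sup-norm, $[M]=\{0,\dots,M-1\}$, and $\Gamma_m^n=\{0,\dots,m\}^n$. Subsets of $\Z^k$ carry the distance induced by $\|\cdot\|$.

\begin{lemma}\label{reduce}
Let $M\ge2$ and $0<\theta<1$. Suppose that for all large $k$, every $S\subset[M]^k$ with $|S|\ge M^{(1-\theta)k}$ satisfies $c_\HH(S)>D$. Then $\Delta_\HH(D)\ge\theta$.
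\end{lemma}

\begin{proof}
For large $k$ and $M^{k-1}<n\le M^k$, any $n$-point subset of $[M]^k$ shows that $R_\HH(n,D)\le(Mn)^{1-\theta}$.
\end{proof}

\begin{example}\label{examples}
\begin{enumerate}
\item Spaces of nonnegative Alexandrov curvature satisfy
\[3\sum_{i=1}^3d^2(x_0,x_i)\ge\sum_{1\le i<j\le3}d^2(x_i,x_j),\]
see \cite{LP}. The star with three unit edges violates this inequality, so these spaces form a non-universal class. The inequality also holds in the space of metric measure spaces with the $L^2$-distortion distance \cite{St}.
\item A Banach space is non-universal if and only if it has finite cotype \cite{MP,Ri}.
\item Suppose that $c_\HH(X)=1$ for all finite subsets $X$ of Hilbert space. By Dvoretzky's theorem, this includes every infinite dimensional Banach space. Then
\begin{equation}\label{upper}
\Delta_\HH(D)\le 2e/D .
\end{equation}
Indeed, for $0<\theta<1$ every $n$-point metric space has a subset of size at least $n^{1-\theta}$ which embeds into an ultrametric space with distortion $2e/\theta$ \cite{NT}. Finite ultrametric spaces embed isometrically into Hilbert space.
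\end{enumerate}
\end{example}

\begin{remarks}
\begin{itemize}
\item The nonlinear Dvoretzky problem goes back to Bourgain, Figiel and Milman \cite{BFM}. Bartal, Linial, Mendel and Naor \cite{BLMN} proved \eqref{upper} up to a factor of order $\log D$, which was removed in \cite{MN07}.
\item The matching lower bound for Hilbert space in \cite{BLMN} relies on expanders. This route is closed for general hosts: Andoni, Naor and Neiman \cite{ANN} showed that there are no expanders with respect to the quadratic Wasserstein space over $\R^3$.
\item Hamming cubes give $\Delta_\HH(D)\ge cD^{-2}$ for hosts of Markov type 2 \cite{BLMN}, hence for nonnegative curvature \cite{Oh}. Answering a question of Naor, Karamanlis and Kravaris \cite{KK} obtained $cD^{-4}$ for CAT(0) spaces by finding cubes inside large subsets of cubes. Theorem \ref{density} is an $\ell_\infty$-counterpart of their density theorem, with a different proof. Cubes cannot give more than $CD^{-2}\log D$ for these hosts \cite{BLMN}.
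\item For embeddings of the \emph{whole} space, the metric cotype dichotomy \cite{MN08} states that a non-universal host forces distortion $(\log n)^\alpha$ for some $\alpha=\alpha(\HH)>0$. The question whether $\alpha=1$ is always possible is discussed in \cite{Me,ANN}. We treat the analogous question for large subsets. The results below do not decide the question for whole spaces.
\end{itemize}
\end{remarks}

\section{Powers of Finite Metric Spaces}\label{s:powers}

In this section $\HH$ is non-universal. The two lemmas are variants of the rigidity argument in the nonlinear Maurey--Pisier theorem \cite{MN08}. The subsequent iteration adapts the submultiplicativity method of \cite{BMW,MN08} to chains with steps of unequal length.

\subsection{Mixtures}

A \emph{mixture} is a pseudo metric $\rho$ on a finite set whose square is a finite sum
\[\rho^2(x,y)=\sum_\alpha t_\alpha\, d^2_{H_\alpha}\big(F_\alpha(x),F_\alpha(y)\big)\]
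with $t_\alpha\ge0$ and maps $F_\alpha$ into spaces $H_\alpha\in\HH$.

\begin{lemma}\label{mixture}
There are integers $m,n\ge1$ and $\eta\in(0,1)$ such that no mixture on $\Gamma_m^n$ satisfies $(1-\eta)\|u-v\|\le\rho(u,v)\le\|u-v\|$ for all $u,v$.
\end{lemma}

\begin{proof}
Assume the contrary. Every finite metric space with integer distances is a subset of some $\Gamma^n_m$. Hence every metric on a finite set is a limit of mixtures.

Let $(X,d)$ be finite with at least two points. Form a space $X'$ by attaching to each $x\in X$ a new point $x^*$ through an edge of length 1. Consider the functions $d_H^2(F(\cdot),F(\cdot))$ on $X'\times X'$, for $H\in\HH$ and $F:X'\to H$, whose values have the same sum as those of $d^2$. Their closure $\mathcal K$ is compact, and so is its convex hull. Thus $d^2=\sum_\alpha t_\alpha\rho_\alpha^2$ is a finite convex combination of elements $\rho_\alpha^2\in\mathcal K$.

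The vector $v(x,y)=(\sqrt{t_\alpha}\rho_\alpha(x,y))_\alpha$ has Euclidean length $d(x,y)$. For distinct $x,y\in X$ we have $v(x^*,y)\le v(x^*,x)+v(x,y)$ in each entry, while $d(x^*,y)=1+d(x,y)$. Equality in the Euclidean triangle inequality gives $v(x,y)=d(x,y)\,v(x^*,x)$. By symmetry, the unit vector $v(x^*,x)$ does not depend on $x$. So some $\rho_\alpha$ is a positive multiple of $d$ on $X$, and $c_\HH(X)=1$. This contradicts non-universality.
\end{proof}

We fix these $m,n,\eta$ and put $q=2m$. An \emph{axis pair} in $\Gamma_q^n$ consists of two points which differ in only one coordinate, where they equal $0$ and $q$.

\begin{lemma}\label{axis}
Let $\rho$ be a mixture on $\Gamma_q^n$ with $\rho(u,v)\le w$ whenever $\|u-v\|\le1$. Then some axis pair has distance at most $(q-\eta)w$.
\end{lemma}

\begin{proof}
We may assume $w=1$, so that $\rho(u,v)\le\|u-v\|$ for all $u,v$. Suppose that the claim fails. Take distinct $u,v\in\Gamma_m^n$, say with $\|u-v\|=v_i-u_i$. Let $a,b$ arise from $u$ by replacing $u_i$ by $0$ and $q$. Then $\|a-u\|=u_i$ and $\|v-b\|=q-v_i$. Therefore
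\[\rho(u,v)\ge\rho(a,b)-u_i-(q-v_i)>\|u-v\|-\eta\ge(1-\eta)\|u-v\|,\]
contrary to Lemma \ref{mixture}.
\end{proof}

\subsection{The Chain Inequality}

Fix $p\in(1,2]$ with $\lambda:=(q-\eta)q^{-1/p}<1$ and put $C_0=4q/(1-\lambda)$. On a finite metric space $(P,d)$ define
\[
d_p(a,b)=\min\Big\{\Big(\sum_t d(a_{t-1},a_t)^p\Big)^{1/p}:\ a=a_0,a_1,\dots,a_l=b\Big\}.
\]
Products of metric spaces carry the maximum of the distances in the factors.

\begin{proposition}\label{chain}
For every finite metric space $P$ and distinct $a,b\in P$ there is an integer $N$ with the following property. For each 1-Lipschitz map $F:P^N\to H\in\HH$ there are $x,y\in P^N$ with $(x_i,y_i)=(a,b)$ for some $i$ and
\[d_H(F(x),F(y))\le C_0\,d_p(a,b).\]
\end{proposition}

\begin{proof}
Let $G$ be the permutation group of $P$ and $|g|=\max_{x\in P}d(x,gx)$. Let $x$ be uniform in $P^N$, and let $\pi$ be an independent uniform permutation of the $N$ coordinates. For $\mathbf g\in G^N$ put
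\[\Phi(\mathbf g)=\Big(\E\, d_H^2\big(F(\pi x),F(\pi(\mathbf gx))\big)\Big)^{1/2}.\]
Since $\mathbf gx$ is again uniform,
$\Phi(\mathbf h\mathbf g^{-1})^2=\E\, d_H^2(F(\pi(\mathbf gx)),F(\pi(\mathbf hx)))$.
Thus $(\mathbf g,\mathbf h)\mapsto\Phi(\mathbf h\mathbf g^{-1})$ is a mixture. In particular, $\Phi$ is subadditive. Moreover, it is invariant under permutations of the entries, and $\Phi(\mathbf g)\le\max_i|g_i|$.

For $E\subset G$ and $s\le N$ let
\[\Omega_s(E)=\max\{\Phi(g_1,\dots,g_s,1,\dots,1):\ g_1,\dots,g_s\in E\}.\]
Write $E^q$ for the set of products of $q$ elements of $E$. If $1\in E=E^{-1}$ and $ns\le N$, then
\begin{equation}\label{gain}
\Omega_s(E^q)\le(q-\eta)\,\Omega_{ns}(E).
\end{equation}
Indeed, let $\mathbf e_1,\dots,\mathbf e_q$ be $s$-tuples of elements of $E$, and put $\mathbf g_t=\mathbf e_t\cdots\mathbf e_1$. Pull back the above mixture by
\[\Gamma_q^n\ni u\mapsto(\mathbf g_{u_1},\dots,\mathbf g_{u_n},1,\dots,1).\]
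Neighbors have distance at most $\Omega_{ns}(E)$, and every axis pair has distance $\Phi(\mathbf g_q,1,\dots,1)$. So Lemma \ref{axis} applies.

For $r>0$ let $B_r=\{g:|g|\le r\}$, and let $E_r$ be the set of all products $g_1\cdots g_l$ with $\sum|g_t|^p\le r^p$. Put $r'=q^{-1/p}r$. Cut such a product into pieces, ending a piece as soon as its sum exceeds $(r')^p$. Including the remainder there are at most $q$ pieces, each in $E_{r'}B_r$. Hence $E_r\subset(B_rE_{r'}B_r)^q$, and \eqref{gain} gives
\[\Omega_s(E_r)\le(q-\eta)\big(2r+\Omega_{ns}(E_{r'})\big).\]

Now take $r=d_p(a,b)$, $s=|P|$ and $N=n^ts$, where $q^{-t/p}r$ is smaller than all positive distances in $P$. Then $E_{q^{-t/p}r}=\{1\}$, and $t$ iterations yield $\Omega_s(E_r)\le2qr/(1-\lambda)=C_0r/2$.

The transpositions along an optimal chain compose to an element $g\in E_r$ with $ga=b$. Let $\mathbf g$ consist of $s$ copies of $g$, followed by identities. With probability at least $1/2$, one of $x_1,\dots,x_s$ equals $a$. With probability at least $3/4$, the images of $\pi x$ and $\pi(\mathbf gx)$ have distance at most $C_0r$. Both events occur for some outcome.
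\end{proof}

\section{Couplings with Laws of Small Variation}\label{s:smooth}

For a random vector $Z$ in $\Z^k$ with law $\mu$ put
\[\TV(Z)=\frac1k\sum_{i=1}^k\sum_{z\in\Z^k}\big(\mu(z)-\mu(z+e_i)\big)_+ .\]
We write $h$ for differential entropy. Couplings with a common marginal will be glued without further comment. The next argument is an $L^\infty$-version of the variational step in \cite{JKO}.

\begin{lemma}\label{variation}
Let $V$ be a bounded random vector in $\R^k$ with finite entropy, and let $\sigma,\delta>0$. Suppose that $h(V')\le h(V)+\sigma k$ whenever $\|V'-V\|\le\delta$ a.s. Then one such $V'$ satisfies $\TV(\lfloor V'\rfloor)\le\sigma/\delta$.
\end{lemma}

\begin{proof}
Put $b=2\sigma k/\delta$. Maximize $h(V')-b\cdot\operatorname{ess\,sup}\|V'-V\|$ over the weakly compact set of joint laws with $\|V'-V\|\le\delta$. The functional is upper semicontinuous, so a maximizer exists. Comparison with $V'=V$ shows that it has a density $f$ and satisfies $\|V'-V\|\le\delta/2$.

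Let $\xi$ be a smooth, compactly supported vector field with $\|\xi\|\le1$. For small $t>0$, the vector $V'+t\xi(V')$ is admissible. Its entropy is $h(V')+\E\log\det(1+t\nabla\xi(V'))$. Hence $\E\operatorname{div}\xi(V')\le b$.

Choose $\xi_i(x)=\int_0^1\phi_i(x-te_i)\,dt$ with test functions $|\phi_i|\le1$. Then $\partial_i\xi_i(x)=\phi_i(x)-\phi_i(x-e_i)$. Taking the supremum over the $\phi_i$ gives
\[\sum_i\int|f(x)-f(x+e_i)|\,dx\le b.\]
The positive parts contribute half of this sum. Integration over unit cubes proves the claim.
\end{proof}

\begin{corollary}\label{smooth}
Let $X$ be uniformly distributed on $S\subset[M]^k$ and $0<\eps<1$.
\begin{enumerate}
\item Let $|S|\ge e^{-\eps k}M^k$. For every integer $\delta\in[1,\eps M]$ there is a random vector $Z$ in $\Z^k$ with $\|Z-X\|\le\delta$ and $\TV(Z)\le3\eps/\delta$.
\item Let $|S|\ge M^{(1-\eps)k}$ and $M\ge2^{1/\eps}$. For some integer $\delta\in[1,M]$ there is a random vector $Z$ in $\Z^k$ with $\|Z-X\|\le2\delta$ and $\TV(Z)\le3\eps/\delta$.
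\end{enumerate}
\end{corollary}

\begin{proof}
Let $V$ be the sum of $X$ and an independent uniform point of $[0,1)^k$. Then $h(V)=\log|S|$ and $\lfloor V\rfloor=X$. A vector within distance $\delta$ of $V$ has entropy at most $k\log(M+2\delta)$. Thus (i) follows from Lemma \ref{variation} with $\sigma=3\eps$.

For (ii), put $J=\lceil\log_2M\rceil\ge1/\eps$. Let $V_j$ have maximal entropy among the vectors within distance $2^j$ of $V$. Then
\[h(V_J)-h(V_0)\le k(\log5+\eps\log M)\le3\eps Jk .\]
So $h(V_{j+1})-h(V_j)\le3\eps k$ for some $0\le j<J$. Apply Lemma \ref{variation} to $V_j$ with $\delta=2^j$ and $\sigma=3\eps$.
\end{proof}

\section{Moving Several Coordinates at Once}\label{s:product}

From now on, $k$ tends to infinity through an infinite set of integers. Random objects and subsets of $\Z^k$ may depend on $k$, whereas alphabets and the parameters $L,N$ do not. We denote by $\mathbf i$ a uniform element and by $\mathbf I$ a uniform $N$-element subset of $\{1,\dots,k\}$, independent of everything else.

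Let $\Sigma$ be a finite set of pairs $(z,Q)$ with $z\in\Z$. We call its elements \emph{letters} and $z$ the \emph{position} of the letter. Let $Y=(Y_1,\dots,Y_k)$ be any random element of $\Sigma^k$, and let $Z$ be its vector of positions.

\begin{proposition}\label{product}
Let $L\ge1$. On an extension of the probability space there are random strings of letters $T_i=(Y_i^0,\dots,Y_i^{R_i})$, where $0\le R_i\le L$ and $Y_i^a$ has position $Z_i+a$, with the following properties.
\begin{enumerate}
\item $\PP(R_i\ge a,\ Y_i^a=y)\le\PP(Y_i=y)$ for all $i,a,y$.
\item $\PP(R_{\mathbf i}<a)\le a\TV(Z)+o(1)$ for $1\le a\le L$.
\item Let $N$ be fixed, and let sets $\G_I\subset\Sigma^I\times\Z^{I^c}$ satisfy $\PP\big((Y_{\mathbf I},Z_{\mathbf I^c})\in\G_{\mathbf I}\big)\to1$. Then, with probability tending to $1$, for \emph{all} choices of $a_i\in\{0,\dots,R_i\}$, $i\in\mathbf I$, there is $z'$ with
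\[\|z'-Z_{\mathbf I^c}\|\le1\qquad\text{and}\qquad\big((Y_i^{a_i})_{i\in\mathbf I},z'\big)\in\G_{\mathbf I}.\]
\end{enumerate}
\end{proposition}

\subsection{Pinning and Blurring}

Choose $s\in[0,k^{-1/2}]$ and $t\in[0,k^{-1/4}]$ uniformly. Given these, declare each index $l$ \emph{pinned} with probability $s$ and \emph{blurred} with probability $t$, and choose a fair bit $\beta_l$. All choices are made independently of each other and of $Y$.

A \emph{cell} is a set $\{b,b+1\}\subset\Z$. Let $C_l$ be the cell containing $Z_l$ whose left point has parity $\beta_l$. Put $O_l=C_l$ if $l$ is blurred, and $O_l=\{Z_l\}$ otherwise. Put $\Pi_l=Y_l$ if $l$ is pinned, and let $\Pi_l$ be a dummy symbol otherwise. Finally, let
\[\F_I=\sigma(s,t,O_{I^c},\Pi_{I^c}).\]
Shannon entropy and mutual information are denoted by $\Ent$ and $\Inf$. The part of the next proof which varies $s$ is the pinning argument of \cite{Mo,RT}.

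\begin{lemma}\label{information}
Fix $N\ge1$ and write $I'=I\setminus\{i\}$. On average over the $N$-element sets $I$ and over $i\in I$,
\begin{align}
\Inf(Z_i\,;\,Y_{I'},\Pi_{I^c}\mid C_i,O_{I^c},s,t)&\to0,\label{inf1}\\
\Inf(Y_i\,;\,Y_{I'}\mid C_i,\F_I)&\to0.\label{inf2}
\end{align}
\end{lemma}

\begin{proof}
Fix $I'$ and let $A$ be its complement, so that $i$ is uniform in $A$.

First fix $s$ and the set $B\subset A$ of pinned indices, and put $W=(Y_{I'},Y_B)$. The entropy $\Ent(W\mid O_A)$ is affine in the blurring probability of each single index. Therefore
\[\frac{d}{dt}\Ent(W\mid O_A)=\sum_{i\in A}\Inf(Z_i\,;W\mid C_i,O_{A\setminus\{i\}}).\]
This entropy lies between $0$ and $(N+|B|)\log|\Sigma|$, and $\E|B|\le k^{1/2}$. Averaging over $t,i,B$ and $s$ bounds the left side of \eqref{inf1} by $O(k^{-1/4})$.

Next fix $t$. In the same way,
\[-\frac{d}{ds}\Ent(Y_{I'}\mid O_A,\Pi_A)=\sum_{i\in A}\Inf(Y_i\,;Y_{I'}\mid O_A,\Pi_{A\setminus\{i\}}).\]
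Hence $\Inf(Y_i;Y_{I'}\mid O_i,\F_I)$ is $O(k^{-1/2})$ on average. For large $k$, the index $i$ is unblurred with probability $1-t\ge1/2$. So the same bound holds for $\Inf(Y_i;Y_{I'}\mid Z_i,\F_I)$. By the chain rule, the left side of \eqref{inf2} is the sum of this quantity and $\Inf(Z_i;Y_{I'}\mid C_i,\F_I)$. The latter is at most the left side of \eqref{inf1}.
\end{proof}

\subsection{Construction of the Strings}

\begin{proof}[Proof of Proposition \ref{product}]
Let $\nu_i$ and $\bar\nu_i$ be the conditional laws of $Y_i$ and $Z_i$ given $\F_{\{i\}}$. Choose independent uniform variables $U_i\in(0,1)$. Let $R_i$ be the largest $r\le L$ such that
\[\bar\nu_i(Z_i+a)>U_i\,\bar\nu_i(Z_i)\qquad\text{for }a=0,\dots,r.\]
Put $Y_i^0=Y_i$. For $1\le a\le R_i$, sample $Y_i^a$ from $\nu_i$ conditioned on the position $Z_i+a$.

(i) Given $\F_{\{i\}}$, the event $\{Z_i=b-a,\ R_i\ge a\}$ has probability at most $\bar\nu_i(b)$. Thus
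\begin{equation}\label{dominate}
\PP(R_i\ge a,\ Y_i^a=y\mid\F_{\{i\}})\le\nu_i(y),
\end{equation}
and we take expectations.

(ii) We have
\[\PP(R_i<a\mid\F_{\{i\}})=\sum_b\Big(\bar\nu_i(b)-\min_{0\le c\le a}\bar\nu_i(b+c)\Big)\le a\sum_b\big(\bar\nu_i(b)-\bar\nu_i(b+1)\big)_+ .\]
The expectation of the last sum is $2\E(2\vartheta_i-1)_+$, where $\vartheta_i$ is the probability, given $C_i$ and $\F_{\{i\}}$, that $Z_i$ is the left point of $C_i$. By \eqref{inf1} with $N=1$ and Pinsker's inequality, removing the $\Pi_l$ from the conditioning changes this expectation by $o(1)$ on average over $i$. By Jensen's inequality, adding all $Z_l$, $l\ne i$, to the conditioning afterwards can only increase it. The average over $i$ is then exactly $\TV(Z)$.

(iii) Write $I=\mathbf I$. Let $\nu$ be the conditional law of $Y_I$ given $\F_I$, with marginals $\pi_i$. Identify a cell with the set of letters whose position lies in it. Put
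\[\kappa=\sum_{i\in I}\ \sum_{c}\ \sum_{y\in c}\ \sum_{w\in\Sigma^{I\setminus\{i\}}}\big|\nu(y,w)-\pi_i(y\mid c)\,\nu(c,w)\big|,\]
where $c$ runs through the cells with $\pi_i(c)>0$ and the first argument of $\nu$ refers to coordinate $i$. By \eqref{inf2} and Pinsker's inequality, $\E\kappa\to0$. Let $\zeta$ be the probability, given $\F_I$, that $(Y_I,Z_{I^c})\notin\G_I$. By assumption, $\E\zeta\to0$.

Fix $\tau\in(0,1)$ and put $\alpha=\tau(\tau^2/2)^{NL}$. In view of \eqref{dominate}, the following statements hold outside an event of probability at most $(|\Sigma|^N+N(L+1)|\Sigma|)\tau+o(1)$:
\begin{itemize}
\item no index in $I$ is pinned or blurred;
\item $\nu(Y_I)\ge\tau$, and $\nu_i(y)\ge\tau$ for each $i\in I$ and each letter $y$ of $T_i$;
\item $NL\kappa+\zeta<\alpha$.
\end{itemize}
Assume them. For $i\in I$, let $W$ be the set of $w\in\Sigma^{I\setminus\{i\}}$ with positions $Z_{I\setminus\{i\}}$. Then $\nu_i(y)=\nu(y,W)/\nu(\Sigma,W)$, so $\nu(y,W)\ge\tau^2$ for each letter $y$ of $T_i$. For every cell $c\ni y$ this implies $\pi_i(y\mid c)\ge\tau^2-\kappa\ge\tau^2/2$.

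Consecutive letters $y,y'$ of $T_i$ lie in a common cell. Hence, for \emph{every} $w\in\Sigma^{I\setminus\{i\}}$,
\[\nu(y',w)\ge\frac{\tau^2}{2}\,\nu(y,w)-\kappa .\]
Each tuple $\mathbf y=(Y_i^{a_i})_{i\in I}$ is reached from $Y_I$ in at most $NL$ such steps. It follows that $\nu(\mathbf y)\ge\alpha-NL\kappa>\zeta$. So, given $\F_I$, the pair $(Y_I,Z_{I^c})$ takes some value $(\mathbf y,z')\in\G_I$ with positive probability. For $l\notin I$, both $z'_l$ and the actual $Z_l$ lie in $O_l$. Thus $\|z'-Z_{I^c}\|\le1$. Since $\tau$ was arbitrary, this proves (iii).
\end{proof}

\section{Grids in Large Sets and Nonpositive Curvature}

\begin{theorem}\label{density}
Let $m,N\ge1$, $\eps=\frac1{108m}$ and $M\ge2^{108m}$. For all sufficiently large $k$, every $S\subset[M]^k$ with $|S|\ge M^{(1-\eps)k}$ contains an image of $\Gamma_m^N$ under a map of distortion at most $2$.
\end{theorem}

\begin{proof}
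Suppose that there are counterexamples for infinitely many $k$. Take $X,Z,\delta$ from Corollary \ref{smooth}(ii). Passing to a subsequence, we may assume that $\delta$ does not depend on $k$.

Apply Proposition \ref{product} to $Y_i=(Z_i,X_i)$ with $L=18m\delta$ and $|\mathbf I|=4N$. Let $\G_I$ consist of those $((z_i,x_i)_{i\in I},z_{I^c})$ for which $x_I$ extends to a point $x\in S$ with $\|x-z\|\le2\delta$. Since $L\TV(Z)\le1/2$, with probability at least $1/4-o(1)$ there are $N$ indices $i_1,\dots,i_N\in\mathbf I$ with $R_{i_l}=L$. Fix an outcome for which this and the conclusion of (iii) hold.

For $u\in\Gamma_m^N$ choose $a_{i_l}=18\delta u_l$, and $a_i=0$ for the other $i\in\mathbf I$. We obtain $F(u)\in S$ with
\[\Big\|F(u)-Z-18\delta\sum_lu_le_{i_l}\Big\|\le2\delta+1\le3\delta .\]
Consequently $12\delta\|u-v\|\le\|F(u)-F(v)\|\le24\delta\|u-v\|$, a contradiction.
\end{proof}

\begin{corollary}\label{sharp}
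\begin{enumerate}
\item Suppose that $\sup_Nc_\HH(\Gamma_m^N)\ge m/b$ for some $b>0$ and all even $m$. Then for all $D\ge1$,
\[\Delta_\HH(D)\ge\frac1{216(b+1)D}.\]
\item For all $D\ge1$, \ $\dfrac1{2400\,D}\le\Delta_{\mathrm{CAT}(0)}(D)\le\dfrac{2e}D$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Take an even $m$ with $2bD<m\le2(b+1)D$, and then $N$ with $c_\HH(\Gamma_m^N)>2D$. Apply Theorem \ref{density} and Lemma \ref{reduce}.

(ii) We use the sharp metric cotype inequality of Eskenazis, Mendel and Naor \cite[Theorem 5]{EMN}. For even $m$, every map $f$ from $(\Z/2m\Z)^N$ into a CAT(0) space satisfies
\[\sum_{i=1}^N\E\, d^2\big(f(x+me_i),f(x)\big)\le(4\sqrt N+m)^2\,\E\, d^2\big(f(x+\omega),f(x)\big),\]
where $x$ and $\omega\in\{-1,1\}^N$ are independent and uniform. Take $N=m^2$. Fold each coordinate onto $\{0,\dots,m\}$ by its distance from $0$. The folded images of $x$ and $x+me_i$ have mean distance $m/2$. Composing the folding with a map of Lipschitz constant 1 and distortion $D'$ on $\Gamma_m^N$, we get $N(m/2D')^2\le25m^2$. Hence $D'\ge m/10$, and (i) applies with $b=10$. The upper bound is \eqref{upper}.
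\end{proof}

\section{The Dichotomy}

In a general non-universal host, $\Gamma_m^N$ may have distortion $m^\beta$ for an arbitrarily small $\beta>0$. We therefore replace the path $\{0,\dots,m\}$ by a space whose gaps are controlled at many scales.

Let $\HH$ be non-universal, with $p$ and $C_0$ as in Section \ref{s:powers}. For a large integer $J$, let $K$ be the least power of 2 with $K\ge J^{2/(p-1)}$. Put
\[\eps=2^{-J},\qquad M=(2K)^J,\qquad L=M/8,\qquad\Lambda=\log_2M,\]
as well as $\delta_j=K^j$ for $0\le j\le J$ and $\delta_{-1}=0$. For $J\ge J_0(p)$ we have
\begin{equation}\label{parameters}
J\ge7,\qquad K\ge4,\qquad 2\Lambda\le J^2\le K^{p-1},\qquad K\Lambda\le J^{B}\quad\text{with }B=\frac{2p}{p-1}.
\end{equation}
Let sets $S\subset[M]^k$ with $|S|\ge e^{-\eps k}M^k$ be given for infinitely many $k$.

\subsection{Trees and Their Realization}

\begin{definition}
A \emph{tree of level $-1$} is an integer $x$. Its origin is $x$, and it has a single leaf, of position $x$. A \emph{tree of level $j\ge0$} is a string
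\[T=\big((z,Q_0),(z+1,Q_1),\dots,(z+R,Q_R)\big),\qquad 0\le R\le L,\]
where each $Q_a$ is a tree of level $j-1$ with origin within $2\delta_j$ of $z+a$. We call $z$ the \emph{origin} and $R=R(T)$ the \emph{reach} of $T$. The \emph{leaves} of $T$ are the pairs $(a,v)$, where $v$ is a leaf of $Q_a$, and $\pos(a,v)=\pos v$. The set $P(T)$ of leaves carries the distance
\[d\big((a,v),(a',v')\big)=\begin{cases}d(v,v')&\text{if }a=a',\\ \max\{8\delta_j,\,|\pos v-\pos v'|\}&\text{if }a\ne a'.\end{cases}\]
\end{definition}

This is a metric, being the maximum of an ultrametric and the difference of positions.

Let $X$ be uniform on $S$ and $Z^{-1}=X$. Since $\delta_J=\eps M$, Corollary \ref{smooth}(i) provides $Z^0,\dots,Z^J$ on a common probability space with
\[\|Z^j-X\|\le\delta_j,\qquad\TV(Z^j)\le3\eps/\delta_j .\]
Put $T_i^{-1}=X_i$. For $j=0,\dots,J$, let $T_i^j$ be the strings which Proposition \ref{product} associates with $Y_i=(Z_i^j,T_i^{j-1})$. By induction and part (i) of that proposition, $T_i^j$ is almost surely a tree of level $j$ with origin $Z_i^j$. It takes values in a finite set which does not depend on $k$.

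A family $(T_i)_{i\in I}$ of trees of level $j$ is \emph{realized at} $z\in\Z^{I^c}$ if there is a 1-Lipschitz map $F:\prod_{i\in I}P(T_i)\to S$ such that, for all $v$,
\[F(v)_i=\pos v_i\quad(i\in I),\qquad\|F(v)_{I^c}-z\|\le4\delta_j .\]

\begin{lemma}\label{realize}
For fixed $N=|\mathbf I|$ and each $j$, the family $(T_i^j)_{i\in\mathbf I}$ is realized at $Z^j_{\mathbf I^c}$ with probability tending to $1$.
\end{lemma}

\begin{proof}
For $j=-1$ this holds because $X\in S$. For $j\ge0$, let $\G_I$ consist of those $((z_i,Q_i)_{i\in I},z')$ for which $(Q_i)_{i\in I}$ is realized at a point within $\delta_j+\delta_{j-1}$ of $z'$. By induction, Proposition \ref{product}(iii) applies.

Thus, with probability tending to 1, every choice $(a_i)$ of one subtree in each $T_i^j$ has a realization. Outside $\mathbf I$, its values lie within $1+\delta_j+5\delta_{j-1}\le4\delta_j$ of $Z^j$. Let $F$ be the union of these maps. If $v$ and $v'$ belong to different choices, their distance is at least $8\delta_j$. This bounds the difference of $F(v)$ and $F(v')$ outside $\mathbf I$. Inside $\mathbf I$ the differences are those of the positions. So $F$ is 1-Lipschitz.
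\end{proof}

\subsection{The Cost of Crossing a Tree}

For a tree $T$ of level $j\ge0$ and $0\le a\le R(T)$, define the leaf $u_T(a)=(a,u_{Q_a}(0))$. At level $-1$, $u_T(0)$ is the only leaf. Since $2\delta_j+3\delta_{j-1}\le3\delta_j$, induction gives
\begin{equation}\label{position}
|\pos u_T(a)-(z+a)|\le3\delta_j .
\end{equation}
Put $w_j=(8\delta_j)^p$. For $\ell\le R(T)$ let
\[e(T,\ell)=\Big(d_p\big(u_T(0),u_T(\ell)\big)^p-2w_j\Big)_+ ,\]
and let $e(T,\ell)=0$ for $\ell>R(T)$.

\begin{lemma}\label{cost}
Define $\gamma_0=8^p$ and $\gamma_j=\Lambda(\gamma_{j-1}+6\eps w_j/\delta_{j-1})$. For $0\le j\le J$ and each power of two $\ell\le L$,
\[\E\,e(T^j_{\mathbf i},\ell)\le\gamma_j\ell+o(1).\]
Moreover, $\gamma_JL\le2K\Lambda w_J$.
\end{lemma}

\begin{proof}
The function $d_p^p$ satisfies the triangle inequality. Call $d_p(u_T(a),u_T(a+\ell'))^p$ the \emph{cost} of the interval $[a,a+\ell']$. By \eqref{position}, an interval of length 1 costs at most $w_j$. This settles the case $j=0$.

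Let $j\ge1$ and $R(T)\ge\ell$. Call $[a,a+\ell']\subset[0,\ell]$ \emph{open} if $R(Q_a)\ge\ell'$, and \emph{blocked} otherwise. An open interval can be crossed by a chain inside $Q_a$ up to the leaf $(a,u_{Q_a}(\ell'))$, followed by one step to $u_T(a+\ell')$. Both of these leaves have position within $3\delta_j$ of $z+a+\ell'$, so the last step has length $8\delta_j$. The interval therefore costs at most
\[e(Q_a,\ell')+2w_{j-1}+w_j\le e(Q_a,\ell')+2w_j .\]

Bisect $[0,\ell]$ repeatedly, stopping at intervals which are open or have length 1. The number of final intervals exceeds the number of bisections by one, and only blocked intervals are bisected. Hence
\[e(T,\ell)\le\sum_{[a,a+\ell']}\Big(e(Q_a,\ell')+2w_j\,1_{\{R(Q_a)<\ell'\}}\Big),\]
where the sum runs over \emph{all} dyadic subintervals of $[0,\ell]$ of length at least 1.

Take $T=T^j_{\mathbf i}$ and integrate over the event $\{R(T)\ge\ell\}$. By Proposition \ref{product}(i), the integral of each summand is at most
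\[\E\,e(T^{j-1}_{\mathbf i},\ell')+2w_j\,\PP\big(R(T^{j-1}_{\mathbf i})<\ell'\big)\le\Big(\gamma_{j-1}+\frac{6\eps w_j}{\delta_{j-1}}\Big)\ell'+o(1).\]
Here we used the induction hypothesis and Proposition \ref{product}(ii). The lengths $\ell'$ add up to at most $\Lambda\ell$. This proves the first claim.

By \eqref{parameters}, the numbers $g_j=\gamma_j\delta_j/w_j$ satisfy $g_0=1$ and $g_j\le\frac12g_{j-1}+6\eps K\Lambda$. So $g_J\le2^{-J}+12\eps K\Lambda\le13\eps K\Lambda$. The second claim follows since $L=\delta_J/(8\eps)$.
\end{proof}

\subsection{The Lower Bound for the Defect}

\begin{theorem}\label{main}
For every non-universal host $\HH$ there are $c,A>0$ such that
\[\Delta_\HH(D)\ge\frac{c}{D(\log D)^A}\qquad\text{for all }D\ge2 .\]
\end{theorem}

\begin{proof}
We first show that the sets $S$ considered above satisfy, for all large $k$,
\begin{equation}\label{final}
c_\HH(S)\ge\frac{2^J}{1280\,C_0\,J^B}.
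\end{equation}
Call a tree $T$ of level $J$ \emph{good} if $R(T)=L$ and $e(T,L)\le8K\Lambda w_J$. By Proposition \ref{product}(ii), the first condition fails for $T^J_{\mathbf i}$ with probability at most $3/8+o(1)$. By Lemma \ref{cost} and Markov's inequality, the second one fails with probability at most $1/4+o(1)$. So $T^J_{\mathbf i}$ is good with probability at least $1/4$ for large $k$.

In a good tree, the leaves $a=u_T(0)$ and $b=u_T(L)$ satisfy
\[d_p(a,b)\le(10K\Lambda w_J)^{1/p}\le80K\Lambda\delta_J,\qquad|\pos a-\pos b|\ge L-6\delta_J\ge\frac{\delta_J}{16\eps}.\]
The trees $T^J_i$ range over a finite set $\mathcal T$ independent of $k$. Let $N_0$ bound the integers which Proposition \ref{chain} assigns to $(P(T),a,b)$ for the good $T\in\mathcal T$. Take $|\mathbf I|=8N_0|\mathcal T|$. With probability at least $1/8$, at least one eighth of the trees $T_i^J$, $i\in\mathbf I$, are good. In that case $N_0$ of them equal the same good tree $T$. By Lemma \ref{realize}, for large $k$ there is such an outcome for which the family is also realized.

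Let $N\le N_0$ be the integer assigned to $T$. Keep $N$ of the factors equal to $P(T)$, and fix a leaf in each of the others. This gives a 1-Lipschitz map $F:P(T)^N\to S$ with
\[\|F(x)-F(y)\|\ge\max_i|\pos x_i-\pos y_i| .\]
Let $f:S\to H\in\HH$ have Lipschitz constant 1 and distortion $D'$. Proposition \ref{chain}, applied to $f\circ F$, yields
\[\frac{\delta_J}{16\eps D'}\le80\,C_0K\Lambda\delta_J .\]
Together with \eqref{parameters} this is \eqref{final}.

The sequence of sets was arbitrary. Hence, for large $k$, \eqref{final} holds for \emph{every} $S\subset[M]^k$ with $|S|\ge e^{-\eps k}M^k$. Given $D\ge2$, let $J\ge J_0$ be minimal such that the right side of \eqref{final} exceeds $D$. Then $J\le C\log D$ and $2^J\le CD(\log D)^B$, with $C$ depending only on $\HH$. Lemma \ref{reduce} gives
\[\Delta_\HH(D)\ge\frac{\eps}{\log M}\ge\frac1{2^JJ^2}.\]
This proves the theorem with $A=B+2$.
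\end{proof}

\begin{corollary}
Let $\HH$ be the class of nonnegatively curved Alexandrov spaces, or an infinite dimensional Banach space of finite cotype. Then
\[\lim_{D\to\infty}\frac{\log\Delta_\HH(D)}{\log D}=-1 .\]
\end{corollary}

\begin{proof}
Combine Theorem \ref{main} with Example \ref{examples}.
\end{proof}

We do not know whether the logarithmic factor in Theorem \ref{main} is needed.

\begin{challenge}
Decide whether $\inf_{D\ge1}D\cdot\Delta_\HH(D)>0$ for every non-universal host, in particular for the class of nonnegatively curved Alexandrov spaces.
\end{challenge}

\end{document}
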